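\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\se}{\mathsf e}
\newcommand{\sh}{\mathsf h}
\newcommand{\st}{\mathsf t}
\newcommand{\nn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
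\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Time periodic solutions without symmetry]{Time periodic solutions for the 2D Euler equation\\ near steady states without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible 2D Euler equation in an arbitrary smooth bounded domain. We prove that every nondegenerate smooth steady state is a limit, in the $H^s$ norm of the vorticity for any $s<3/2$, of non-stationary solutions with Lipschitz vorticity and any prescribed time period. This extends a theorem of Castro and Lear on the Taylor--Couette flow. For circular flows the solutions are smooth and $s=3/2$ is allowed. Near the Taylor--Couette flow no larger exponent is possible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

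\subsection{Motivation and background}
Small Gevrey perturbations of the Couette flow relax to shear flows by inviscid damping \cite{BM}. At low regularity this fails. Lin and Zeng \cite{LZ} found non-parallel steady states arbitrarily close to Couette in the $H^s$ norm of the vorticity for $s<3/2$, and they excluded nearby travelling waves for $s>3/2$. Castro and Lear \cite{CL1,CL2} constructed travelling and rotating waves of speed $O(1)$ in the same range $s<3/2$.

All these solutions are steady in a moving frame. Such a frame exists only because the domain and the background flow are invariant under translations or rotations. We show that this invariance is not needed.

\subsection{The Taylor--Couette flow and other steady states}
The Taylor--Couette flow in the annulus $r_1<r<r_2$ has azimuthal velocity $Ar+B/r$ and vorticity $2A$. The main theorem of \cite{CL2} states that, if $B\ne0$, $s<3/2$ and $\epsilon>0$, there is a smooth non-radial rotating solution with $\|\omega-2A\|_{H^s}\le\epsilon$ and angular velocity of order one.

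Let now $D\subset\R^2$ be any bounded connected domain with smooth boundary. Let $\cH$ be the space of $H^1$ functions that vanish on the outer boundary and are constant on each other component of $\p D$, with norm $\|\nabla\phi\|_{L^2}$. The Dirichlet form defines an isomorphism $\Delta:\cH\to\cH^*$, and $\Delta^{-1}f$ is the stream function with vorticity $f$ and no circulation around the holes. We consider steady states
\[
\psi_0\in C^\infty(\overline D)\cap\cH,\qquad \psi_0\not\equiv0,\qquad \omega_0:=\Delta\psi_0=F(\psi_0),\qquad F\in C^\infty(\R).
\]
With $\nabla^\perp=(-\p_2,\p_1)$, the Euler equation with the circulations of $\psi_0$ is
\begin{equation}\label{euler}
\p_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi=\psi_0+\Delta^{-1}(\omega-\omega_0).
\end{equation}
We call $\psi_0$ \emph{nondegenerate} if $\Delta-F'(\psi_0):\cH\to\cH^*$ has trivial kernel. Conditions of this type are standard in the local theory of steady states \cite{CS,CDG}. This one holds whenever $F'\ge0$, and so for every flow of constant vorticity.

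A closed streamline on which $\nabla\psi_0\neq0$ belongs to a family of such curves, labelled by the value $a$ of $\psi_0$. Let $2\pi/\Omega_0(a)$ be their travel time. The streamline is \emph{twisted} if $\Omega_0'(a)\ne0$. For the Taylor--Couette flow this means $B\neq0$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $\psi_0$ be nondegenerate, $0\le s<3/2$ and $\epsilon>0$. There is $\sigma_0$ such that, for every $\sigma\ge\sigma_0$, equation \eqref{euler} has a solution $\omega$, Lipschitz in $(t,x)$, with minimal time period $2\pi/\sigma$ and
\[
\sup_{t\in\R}\|\omega(t)-\omega_0\|_{H^s(D)}\le\epsilon .
\]
If $\omega_0$ is constant and some streamline is twisted, then $\sigma_0$ can be chosen independent of $\epsilon$.
\end{theorem}

In particular, for every $T>0$ the state $\omega_0$ is a limit of non-stationary $T$-periodic solutions. The flow $\psi_0$ may have separatrices, degenerate stagnation points and streamlines without twist. The last assertion gives a frequency of order one, as in \cite{CL2}, for Taylor--Couette flows between cylinders of arbitrary shape.

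For circular flows we keep the smoothness obtained in \cite{CL2} and reach the endpoint.

\begin{theorem}\label{circular}
Let $D$ be a disc or a circular annulus, and let $\psi_0\in C^\infty(\overline D)$ be any radial function. Then the first assertion of Theorem \ref{main} holds with $s=3/2$ and with $C^\infty$ rotating solutions $\omega(r,\theta-\lambda t)$. For the Taylor--Couette flow with $B\neq0$, one can prescribe any minimal angular period $2\pi/m$, $m\ge1$, and any $\lambda$ strictly between $A+B/r_1^2$ and $A+B/r_2^2$.
\end{theorem}

The exponent $3/2$ cannot be increased in either theorem.

\begin{theorem}\label{rigid}
Let $\psi_0$ be a Taylor--Couette flow with $B\ne0$, and let $s>3/2$, $T_0>0$. There is $\epsilon>0$ such that every solution of \eqref{euler} with a time period $T\le T_0$ and $\sup_t\|\omega(t)-2A\|_{H^s}\le\epsilon$ is radial and stationary.
\end{theorem}

\begin{remark}
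For non-circular flows we do not know whether $s=3/2$ is allowed, whether $\omega$ can be taken smooth, or whether nondegeneracy can be dropped. Outside the case stated in Theorem \ref{main}, our $\sigma_0$ depends on $\epsilon$.
\end{remark}

\begin{remark}
In \cite{CL2} the flux between the walls is fixed instead of the circulation. For rotating solutions, adding a small rigid rotation passes from one normalization to the other.
\end{remark}

\subsection{Time periodic solutions in the literature}
Besides \cite{LZ,CL1,CL2}, the closest results concern symmetric backgrounds. Guo, Luo and Qin \cite{GLQ} identify the threshold $s=1+1/p$ in $W^{s,p}$ for travelling waves near Couette in the infinite channel, leaving aside the endpoint. Garc\'ia, Hmidi and Mateu \cite{GHM} obtain rotating solutions near truncated monotone vortices, and \cite{CL3} treats the linearized equation near a monotone vortex.

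Non-rigid periodic and quasi-periodic solutions have been obtained by gluing compactly supported vortices \cite{CF}, and by KAM methods for vortex patches \cite{BHM,FHM}. In general simply connected domains, Hassainia, Hmidi and Roulley \cite{HHR} construct time periodic patches concentrated near a point vortex orbit. These constructions do not approximate a given smooth steady state.

In the opposite direction, Enciso, Fern\'andez and Nualart \cite{EFN} show that non-circular annular domains carry steady states with discontinuous vorticity near which, in $L^\infty$, no non-stationary solution can remain. By Theorem \ref{main}, this does not happen in $H^s$, $s<3/2$, for smooth nondegenerate states.

\subsection{Tools and ideas behind the proof}
As in \cite{CL2}, the unknowns are the level curves of the vorticity. As in \cite{LZ,CL2}, a thin layer of vorticity creates a neutral mode. Without symmetry, each level curve sweeps out an invariant torus of a time periodic Hamiltonian system, and resonant tori are expected to break. We therefore make the vorticity constant near all resonant streamlines, so that its gradient lives on a Cantor set. Profiles of this kind were proposed by Grad for the pressure of plasma equilibria \cite{Gr}; see also \cite{KH}.

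The tori are found by a Nash--Moser scheme with a modifying term in the sense of Moser \cite{Mo}, and with an approximate inverse of the type used in \cite{Ze,LGJV}. High regularity is needed only along the level curves, as in Chemin's work on patches \cite{Ch}. Two further points are essential.
\begin{itemize}
\item Integration across the streamlines absorbs the small divisors. The nonlocal part of the linearized equation becomes a Rayleigh operator that is bounded in the energy space.
\item The Cantor set depends on the frequencies of the solution, and streamlines without twist cannot be avoided. We pin their frequencies at badly approximable values, and we determine all the other frequencies by Schauder's theorem.
\end{itemize}

\subsection{Notation and organization of the paper}
We write $\T=\R/2\pi\mathbb Z$ and $v\wedge v'=v_1v_2'-v_2v_1'$, so that $v\wedge\nabla^\perp H=v\cdot\nabla H$. The time phase is $\varphi=\sigma t$. Integrals in $\varphi$ use the measure $d\varphi/2\pi$, and $\HH=L^2(\T_\varphi;\cH)$. Fourier series are written $\sum f_{kn}(a)e^{i(k\varphi-n\theta)}$, and $\av f=f_{00}$. In the proof of Theorem \ref{main} we may assume $1<s<3/2$, and we fix $\tau$ with $\tau(3-2s)\ge2$.

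Section \ref{s:form} sets up the equation for the level curves, and Sections \ref{s:setting} and \ref{s:linear} solve it. Section \ref{s:profile} constructs the vorticity profile, and Section \ref{s:main} proves Theorem \ref{main}. Section \ref{s:circ}, which is independent of the rest, proves Theorems \ref{circular} and \ref{rigid}. The Appendix contains the preliminary reductions.

\section{Formulation of the problem}\label{s:form}

\subsection{Prepared steady states}
Let $\psi$ be a smooth steady state. On a family of regular closed streamlines there are coordinates $(\theta,a)$ with
\[
\psi=a,\qquad\nabla^\perp\psi=\Omega(a)\p_\theta,\qquad dx=\Omega^{-1}d\theta\,da .
\]
We call $\psi$ \emph{flat} if the following two conditions hold.
\begin{itemize}
\item $\nabla\omega$ is supported in the interior of a nonempty finite union $\cA\subset D$ of disjoint closed annuli filled by such streamlines.
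\item $L=\Delta-\p_a\omega:\cH\to\cH^*$ is invertible.
\end{itemize}
We write $\cA=\T\times S$, where $S$ is a disjoint union of intervals, one for each annulus. A flat state is \emph{prepared} if $\Omega'\neq0$ on $\p S$ and all the zeros of $\Omega'$ in $S$ are simple.

Let $\psi$ be flat, and let $p$ be a smooth compactly supported function of $a$ on a family of streamlines. Add $\st p$ to the local relation between $\omega$ and $\psi$ along that family. The implicit function theorem gives a smooth curve of flat steady states $\psi^\st$ with the same circulations and with $\dot\psi=L^{-1}p$. Let $\dot\Omega[p]$ be the first variation of the frequency as a function of $a$. The next two results are proved in the Appendix.

\begin{proposition}\label{prep}
Every nondegenerate steady state is a limit, in the $H^s$ norm of the vorticity, of smooth steady states with the same circulations, each of which is either prepared or a circular flow in a disc.
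\end{proposition}

\begin{lemma}\label{control}
Let $\psi$ be flat, and let $a_1,\dots,a_{j_0}$ be distinct interior points of $S$. Put $\pi_0 v=(v(a_j),v'(a_j))_j$. Then $p\mapsto\pi_0\dot\Omega[p]$ maps $C_c^\infty(\operatorname{int}S)$ onto $\R^{2j_0}$.
\end{lemma}

By Proposition \ref{prep} and Theorem \ref{circular}, we may assume until the end of Section \ref{s:main} that $\psi_0$ is prepared. We denote by $a_1,\dots,a_{j_0}$ the zeros of $\Omega_0'$ in $S$, and we put $g_0=\p_a\omega_0$.

\subsection{The equation for the level sets of the vorticity}
For $g\in L^2(S)$, let $\varpi_g$ be the continuous function on $D$ that equals $\omega_0$ on the outer boundary and has gradient $g(a)\nabla\psi_0$ in $\cA$ and $0$ elsewhere. It exists because every closed streamline separates $D$.

The main unknown is a small map $\xi:\T_\varphi\times\cA\to\R^2$. We extend it, by reflections in $a$ and a cutoff, to a map supported in the interior of a slightly larger union of annuli $\cA'$. Put $X=\mathrm{id}+\xi$ and
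\[
\omega=\varpi_g\circ X^{-1},\qquad \psi=\psi_0+\Delta^{-1}(\omega-\omega_0+q_\zeta),\qquad q_\zeta=\zeta Q+\overline{\zeta Q},\qquad \ell(\psi)=\iint\psi\,\overline Q .
\]
Here $\zeta\in\mathbb C$, and $Q=e^{i\varphi}Q_1(x)$ with $Q_1\in C_c^\infty(\cA)$ to be chosen. The functions $\omega,\psi$ do not depend on the extension of $\xi$.

Given a frequency function $\Omega$ on $S$ and a modifying term $\beta(a)$, put
\[
\cD=\sigma\p_\varphi+\Omega(a)\p_\theta,\qquad H=\psi+\beta(a)(\psi_0-a).
\]
In $H$ the label $a$ is a parameter, and $\nabla$ does not act on it. For $z=(\xi,\beta,\zeta)$ and $\varrho\ge0$ define
\begin{equation}\label{F}
\cF(z)=(\se,\ \cE,\ \ell(\psi)-\varrho),\qquad \se=\cD X-\nabla^\perp H(X),\qquad \cE=\Big\langle H(X)-\frac\sigma2X\wedge X_\varphi\Big\rangle-a .
\end{equation}
The condition $\cE=0$ fixes the labelling of the curves. Since $\av{X_\varphi\wedge X_\theta}=0$, we always have
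\begin{equation}\label{exact}
\av{\se\wedge X_\theta}=0 .
\end{equation}

\begin{lemma}\label{recover}
Suppose that $g$ is bounded, that $X$ is $C^1$, and that $\se=0$ and $\beta=0$ on $\{g\neq0\}$. If $\ell(\psi)=\varrho>0$ and $\operatorname{Re}\zeta=0$, then $\zeta=0$, and $\omega(\sigma t,\cdot)$ is a Lipschitz solution of \eqref{euler} with minimal period $2\pi/\sigma$.
\end{lemma}

\begin{proof}
At the point $X$ we have $\p_t\omega+\nabla^\perp\psi\cdot\nabla\omega=\nabla\omega\cdot(\nabla^\perp\psi-\sigma X_\varphi)$. This equals $\Omega\,\nabla\omega\cdot X_\theta=0$ where $g\ne0$, and $\nabla\omega=0$ almost everywhere else. Hence $\omega$ is transported, and
\[
\frac d{dt}\,\frac12\int|\nabla\psi|^2=-\int\psi\,\p_t(\omega+q_\zeta)=-\int\psi\,\p_tq_\zeta .
\]
Integration over a period gives $\varrho(\zeta-\bar\zeta)=0$, so $\zeta=0$. Finally, $\ell(\psi)\ne0$ shows that the first time harmonic of $\psi$ does not vanish.
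\end{proof}

We solve $\cF=0$ in two settings.
\begin{itemize}
\item[(S)] \emph{The steady problem.} Nothing depends on $\varphi$, and $\zeta$ and the last component of $\cF$ are dropped. We put $S_K=S$.
\item[(P)] \emph{The periodic problem.} A closed set $K\subset\R$ is given. On $S_K=\{a\in S:\Omega(a)\in K\}$ we assume $|\sigma k-n\Omega|\ge\gamma(1+|n|)^{-2\tau}$ for all $k\neq0$, $n\in\mathbb Z$ and some $\gamma>0$. We also assume $g=0$ outside $S_K$.
\end{itemize}
In both cases, the first two components of $\cF$ are required to vanish only for $a\in S_K$.

\section{Functional setting and regularity}\label{s:setting}

For functions on $S$, and on $\T^2\times S$ or $\T\times\cA'$, put
\[
\|f\|_Y^2=\int|f|^2da+\sum_j\sup_{\rho>0}\frac1\rho\int_{|a-a_j|<\rho}|f|^2da,\qquad
\|f\|_{r,i}=\sum_{l\le i}\big\|\,\|\p_a^lf\|_{H^r(\T^2)}\big\|_Y .
\]
We abbreviate $\|\cdot\|_r=\|\cdot\|_{r,2}$, and write $Y^2$ for the corresponding space of functions of $a$ alone. We have $L^\infty\subset Y\subset L^2$ and $\sup_a\|f\|_{H^r}\lesssim\|f\|_{r,1}$. Hence the usual Moser estimates for products and for composition with smooth functions hold in $\|\cdot\|_{r,1}$ and $\|\cdot\|_{r,2}$. The product estimate also holds in $\|\cdot\|_{r,0}$ if one factor is measured in $\|\cdot\|_{r,1}$. The Fourier truncations $\Pi_N$ in $(\varphi,\theta)$ are smoothing operators for these scales, so the norms are log-convex in $r$.

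Following \cite{Ha}, we call an expression $P(z)[f_1,\dots,f_l]$, multilinear in the $f_i$, \emph{tame} if for some $\mu$ and all $r$
\[
\|P(z)[f_1,\dots,f_l]\|_r\le C_r\Big((1+\|z\|_{r+\mu})\prod_i\|f_i\|_\mu+\sum_i\|f_i\|_{r+\mu}\prod_{i'\ne i}\|f_{i'}\|_\mu\Big)
\]
for $z$ in a ball of $\|\cdot\|_\mu$. Compositions of tame expressions are tame. The loss $\mu$ will depend only on $\tau$.

The pair $(g,\Omega)$ always stays near $(g_0,\Omega_0)$ in $Y\times Y^2$. Let $\chi$ be smooth and even, with $\chi=0$ near $0$ and $\chi=1$ outside $(-1,1)$. Let $\cD^{-1}$ be the multiplier with symbol $(i(\sigma k-n\Omega))^{-1}$, set to zero at $(0,0)$ and multiplied by $\chi((1+|n|)^{2\tau}(\sigma k-n\Omega)/\gamma)$ when $k\ne0$. It is tame, and on $S_K$ it inverts $\cD$ on functions of mean zero. Put
\[
\cR=\cD^{-1}\p_\theta+\Omega^{-1}\av\cdot .
\]
On functions independent of $\varphi$ we have $\cR=\Omega^{-1}$.

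Let $J=\det DX$, $\mathsf A=J\,DX^{-1}DX^{-T}$ and $\Delta_X=\dv(\mathsf A\nabla\cdot)$. Thus $\Delta_X(f\circ X)=J(\Delta f)\circ X$. Put $\ell_X\phi=\ell(\phi\circ X^{-1})$. The \emph{Rayleigh problem} for $(\phi,\dot\zeta)$ is
\begin{equation}\label{ray}
\Delta_X\phi-\Omega_0\,g\,\cR\phi-J\,q_{\dot\zeta}\circ X=f,\qquad\ell_X\phi=b .
\end{equation}
In case (S), $\dot\zeta$ and the second equation are dropped. Sources $f$ will always be constant on each component of the complement of $\T\times\cA'$, and these constants are included in $\|f\|_{r,0}$.

\begin{lemma}\label{elliptic}
Suppose that $\|\xi\|_3$ is small and that \eqref{ray} defines an isomorphism $\HH\times\mathbb C\to\HH^*\times\mathbb C$ with uniform bounds. Then $(f,b)\mapsto(\phi,\dot\zeta)$ is tame, from the norms $\|f\|_{r,0}$ to the norms $\|\phi\|_{r,2}$ on $\cA'$. The same holds in case \emph{(S)}, and for the equation $\Delta_X\phi=f$.
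\end{lemma}

\begin{proof}
Let $Z$ be $\p_\theta$ times a cutoff in $a$ that equals $1$ on $\cA'$. The flows of $Z$ and $\p_\varphi$ preserve area and $\HH$, and they commute with $\Omega_0g\cR$. So we may differentiate along them, using difference quotients.

Let $E_r$ be the sum of the $\HH$ norms of $\p_\varphi^iZ^j\phi$ for $i+j\le r$. We apply the assumed bound to these functions, with the forcing term moved to the right side. The commutators with $\Delta_X$ are operators in divergence form whose coefficients are tangential derivatives of $\mathsf A$. One integration by parts bounds $\ell_X$ of a derivative of order $r$ by $E_{r-1}$. Hence
\[
E_r\lesssim\|f\|_{r,0}+(1+\|\xi\|_{r+3})|\dot\zeta|+\sum_{i=1}^r(1+\|\xi\|_{i+3})E_{r-i}.
\]
Induction and log-convexity give $E_r\lesssim\|f\|_{r,0}+(1+\|\xi\|_{r+3})(\|f\|_{0,0}+|b|)$.

This bounds $\phi$ in $H^1_aH^r\subset L^\infty_aH^r$ on $\cA'$, so $g\cR\phi$ is tame in $\|\cdot\|_{r,0}$. In the coordinates $(\theta,a)$ the equation reads
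\[
\p_aW=\tilde f-\p_\theta(\mathsf a^{\theta a}\phi_a+\mathsf a^{\theta\theta}\phi_\theta),\qquad W=\mathsf a^{aa}\phi_a+\mathsf a^{a\theta}\phi_\theta .
\]
Here $\tilde f$ is tame in $\|\cdot\|_{r,0}$, the coefficients are tame in $\|\cdot\|_{r,1}$, and $\mathsf a^{aa}$ is bounded below. We first obtain $W\in H^1_aH^r$, and hence $\phi_a\in L^\infty_aH^r$. The right side is then tame in $\|\cdot\|_{r,0}$. So $W$, and with it $\phi_a$, is tame in $\|\cdot\|_{r,1}$.
\end{proof}

\begin{lemma}\label{tameF}
For small $\|\xi\|_\mu$, the map $\cF$ and its first two derivatives in $z$ are tame. They depend affinely and boundedly on $(g,\Omega)\in Y\times Y^2$.
\end{lemma}

\begin{proof}
It suffices to treat $\Psi=\psi\circ X$ and $U=(\nabla^\perp\psi)\circ X$. The first solves
\[
\Delta_X(\Psi-\psi_0)=J(\varpi_g+q_\zeta\circ X)-\omega_0-\dv((\mathsf A-I)\nabla\psi_0).
\]
We have $\nabla\omega(X)\cdot X_\theta=0$, $\nabla\omega(X)\cdot X_a=g$ and $X_a\wedge X_\theta=J/\Omega_0$. Therefore
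\begin{equation}\label{gradw}
J\,(\nabla^\perp\omega)\circ X=\Omega_0\,g\,X_\theta .
\end{equation}
Let $\chi_1\in C_c^\infty(\cA')$ equal $1$ near $\cA$ and near the support of the extension of $\xi$. Then
\[
\Delta_X(\chi_1U)=\Omega_0gX_\theta+J(\nabla^\perp q_\zeta)\circ X+[\Delta,\chi_1]\nabla^\perp\Psi .
\]
Apply Lemma \ref{elliptic} to these two equations in turn. Derivatives in $z$ solve equations of the same form, with additional sources such as $\dv(\dot{\mathsf A}\nabla\Psi)$. These are tame in $\|\cdot\|_{r,0}$.
\end{proof}

\section{Analysis of the linear operator}\label{s:linear}

\subsection{An approximate inverse}
Let $\nn$ be the vector orthogonal to $X_\theta$ with $\nn\wedge X_\theta=1$. We write a variation as $\dot X=\alpha X_\theta+\eta\nn$, and put
\[
\phi=\dot\psi\circ X,\qquad\sh=\phi+\dot\beta\,(\psi_0(X)-a).
\]
Since $\dot\omega\circ X=-\dot X\cdot\nabla\omega(X)$, identity \eqref{gradw} gives
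\begin{equation}\label{linphi}
\Delta_X\phi=-\Omega_0g\eta+J\,q_{\dot\zeta}\circ X .
\end{equation}
The matrix $\mathsf M=D\nabla^\perp H(X)$ is trace free, and $\cD X_\theta=\mathsf MX_\theta+\se_\theta$. From this, and from an integration by parts in $\varphi$, we obtain
\begin{equation}\label{line}
\dot\se\wedge X_\theta=\cD\eta+\p_\theta\sh-\dot X\wedge\se_\theta,\qquad \dot\cE=\av\sh+\Omega\av\eta-\av{\dot X\wedge\se}.
\end{equation}
For the purely tangential variation $(\alpha X_\theta,0,0)$ we have $\phi=0$ and $\dot\se=(\cD\alpha)X_\theta+\alpha\se_\theta$.

Let $f=(f_1,f_2,f_3)$ be given, and for the moment let $\dot\beta\in Y^2$ be arbitrary. We determine $(\eta,\phi,\dot\zeta)$ from \eqref{linphi} and
\begin{equation}\label{eta}
\eta=-\cR\sh+\cD^{-1}(f_1\wedge X_\theta)+\Omega^{-1}f_2,\qquad\ell_X\phi=f_3 .
\end{equation}
After elimination of $\eta$, this is a Rayleigh problem. Let $\dot\se^\perp$ be the derivative of $\se$ in the direction $(\eta\nn,\dot\beta,\dot\zeta)$. Let $\cT(z):Y^2\to Y^2$ be the linear map $\dot\beta\mapsto\av{\nn\wedge\dot\se^\perp}$ obtained for $f=0$.

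\begin{lemma}\label{inverse}
Suppose that the Rayleigh problem and $\cT(z)$ are invertible at $z=z_0$. Then for $\|z-z_0\|_\mu$ small there are tame expressions $\cV(z)f$ and $\cB(z)[\se,f]$ such that
\[
d\cF(z)\cV(z)f=f+\cB(z)[\se,f]\quad\text{on }S_K,
\]
whenever $\av{f_1\wedge X_\theta}=0$ on $S_K$. The expression $\cB$ is pointwise in $a$ in its first argument.
\end{lemma}

\begin{proof}
The Rayleigh operator depends on $z$ in a Lipschitz way, so it remains invertible near $z_0$. By Lemmas \ref{elliptic} and \ref{tameF} and the resolvent identity, the same is true of $\cT(z)$. Choose $\dot\beta$ so that $\av{\nn\wedge(f_1-\dot\se^\perp)}=0$, and put
\[
\alpha=\cD^{-1}\big(\nn\wedge(f_1-\dot\se^\perp)\big),\qquad\cV(z)f=(\alpha X_\theta+\eta\nn,\dot\beta,\dot\zeta).
\]
On $S_K$, \eqref{eta} gives $\cD\eta+\p_\theta\sh=f_1\wedge X_\theta$ and $\av\sh+\Omega\av\eta=f_2$. By \eqref{line}, the identity holds with
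\[
\cB[\se,f]=\big(\alpha\se_\theta-\eta(\nn\wedge\se_\theta)\nn,\ -\av{\dot X\wedge\se},\ 0\big).\qedhere
\]
\end{proof}

\subsection{The Nash--Moser iteration}
We now fix a value of $\mu$ that works for all the estimates above.

\begin{lemma}\label{NM}
Let $b\ge\mu$, and let $z_0$ be as in Lemma \ref{inverse}, with $\|z_0\|_{b+63\mu}\le C_0$. If $\|\cF(z_0)\|_{b+\mu}\le\e$ and $\e$ is small enough, there is $z$ with $\cF(z)=0$ on $S_K$ and
\[
\|z-z_0+\cV(z_0)\cF(z_0)\|_b\le C\e^{4/3}.
\]
Along a sequence of data satisfying the hypotheses uniformly, $z$ converges in $C^1$ provided that $g$ converges in $L^2$, $\Omega$ and $z_0$ in $C^1$, and $Q$ in $C^\infty$.
\end{lemma}

\begin{proof}
The error is small only on $S_K$, so we carry along an extension $f_j$ of it. Put $\e_j=\e^{(3/2)^j}$ and $f_0=\cF(z_0)$. At step $j$ let $\Pi=\Pi_N$ with $N^\mu=\e_j^{-1/20}$, and define
\begin{gather*}
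v_j=-\cV(z_j)f_j,\qquad z_{j+1}=z_j+\Pi v_j,\qquad f_{j+1}=\Pi\tilde f+(1-\Pi)\cF(z_{j+1}),\\
\tilde f=-\cB(z_j)[(f_j)_1,f_j]-d\cF(z_j)(1-\Pi)v_j+\int_0^1(1-y)\,d^2\cF(z_j+y\Pi v_j)[\Pi v_j,\Pi v_j]\,dy .
\end{gather*}
By \eqref{exact} and Lemma \ref{inverse}, $f_j=\cF(z_j)$ on $S_K$ for all $j$. We claim that $z_j$ stays close to $z_0$ in $\|\cdot\|_{b+2\mu}$ and that
\[
\|f_j\|_b\le\e_j,\qquad\|f_j\|_{b+62\mu}+\|z_j\|_{b+63\mu}\le\e_j^{-1}.
\]
Assume this at step $j$. Interpolation and the tame estimates give
\[
\|f_j\|_{b+3\mu}+\|v_j\|_{b+2\mu}\lesssim\e_j^{0.9},\qquad\|v_j\|_{b+61\mu}+\|\tilde f\|_{b+60\mu}\lesssim\e_j^{-1}.
\]
Hence $\|(1-\Pi)v_j\|_{b+\mu}\lesssim\e_j^2$ and $\|\tilde f\|_b\lesssim\e_j^{1.8}$. Moreover,
\[
\|z_{j+1}\|_{b+63\mu}+\|\cF(z_{j+1})\|_{b+62\mu}+\|\Pi\tilde f\|_{b+62\mu}\lesssim\e_j^{-1.1},
\]
so $\|(1-\Pi)\cF(z_{j+1})\|_b\lesssim\e_j^2$. For small $\e$ this closes the induction. The limit $z$ satisfies $\|z-z_0-v_0\|_b\lesssim\e^2+\sum_{j\ge1}\e_j^{0.9}\lesssim\e^{4/3}$.

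The iteration converges uniformly with respect to the data, so it suffices to prove continuity of each iterate. A sequence bounded in $\|\cdot\|_r$ is precompact in $C^1_aH^{r-1}$. Each step consists of products, compositions, Fourier multipliers and uniquely solvable linear equations, all with uniform bounds. In each product at most one factor converges only weakly in $L^2_a$, and the others converge uniformly in $a$. Thus every subsequential limit satisfies the equations that define the iterate for the limiting data.
\end{proof}

\subsection{The steady problem}

\begin{lemma}\label{steady}
There is a bounded linear map $\Lambda:Y\to Y^2$, with $\Lambda p'=\dot\Omega[p]$ for $p\in C_c^\infty(\operatorname{int}S)$, that has the following property. If $\|g-g_0\|_Y+\|\Omega-\Omega_0\|_{Y^2}\lesssim\delta$ and $\delta$ is small, then \emph{(S)} has a solution $z_*=(\xi_*,\beta_*)$ with
\[
\|z_*\|_{64\mu}\lesssim\delta,\qquad\|\Omega_0\beta_*-(\Omega-\Omega_0)+\Lambda(g-g_0)\|_{Y^2}\lesssim\delta^{4/3},
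\]
and $\cT(z_*)$ is invertible. The constants do not involve $\sigma$ or $\gamma$.
\end{lemma}

\begin{proof}
At $z=0$ the Rayleigh operator is $\Delta-\Omega_0g/\Omega$, which is $O(\delta)$-close to $L$. Also $\psi_0(X)-a=0$, so $\cT(0)=-\Omega_0$. By Lemma \ref{tameF}, $\|\cF(0)\|_r\le C_r\delta$. Apply Lemma \ref{NM} with $z_0=0$ and $b=64\mu$.

Replacing $\cV(0)$ by its value $\cV_0$ at $(g_0,\Omega_0)$ changes $\cV(0)\cF(0)$ by $O(\delta^2)$. The term $(\Omega-\Omega_0)X_\theta$ of $\cF(0)$ contributes $(\Omega-\Omega_0)/\Omega_0$ to $\beta_*$. The remaining term is linear in $g-g_0$, and it defines $\Lambda$.

At $(g_0,\Omega_0)$ and $z=0$, the linearized system determines $\dot\beta$ uniquely. Indeed, for zero data \eqref{linphi} and \eqref{line} give $\eta=-\phi/\Omega_0$ and $L\phi=0$, so $\eta=0$ and then $\dot\beta=0$. The smooth steady states $\psi^\st$ of Section \ref{s:form} solve (S) with $g=g_0+\st p'$ and $\beta=0$. Differentiating in $\st$ gives $\Lambda p'=\dot\Omega[p]$.
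\end{proof}

\section{The profile function}\label{s:profile}

\subsection{The Cantor set}
Fix a compact interval $I\subset(0,\infty)$ containing a neighbourhood of $\Omega_0(S)$. Fix also a compact interval $S_0\subset\operatorname{int}S$ on which $\Omega_0$ takes none of the values $\Omega_0(a_j)$. For large $\sigma$ choose:
\begin{itemize}
\item an integer $m$ such that $\lambda=\sigma/m$ is a value of $\Omega_0$ on the middle third of $S_0$;
\item numbers $\nu_j=\Omega_0(a_j)+O(1/\sigma)$ with $\sigma/\nu_j\in\mathbb Z+\sqrt2$.
\end{itemize}
The admissible frequency functions form the set
\[
\cC=\{\Omega:\ \|\Omega-\Omega_0\|_{Y^2}\le\delta,\quad\Omega(a_j)=\nu_j,\quad\Omega'(a_j)=0\ \text{ for all }j\}.
\]
It is convex, compact in $C^1$, and nonempty for large $\sigma$. For $\Omega\in\cC$, the definition of $Y$ gives $|\Omega'-\Omega_0'|\lesssim\delta|a-a_j|$ near $a_j$. Put $d(y)=\min(1,\min_j|y-\nu_j|)$. For small $\delta$, the function $\Omega$ is monotone between the points $a_j$, and
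\begin{equation}\label{twist}
|\Omega'|\gtrsim d(\Omega)^{1/2}.
\end{equation}

A \emph{resonance} is a number $c=\sigma k/n\in I$ with integers $k,n\ge1$. Thus $n\simeq\sigma k$. Since $\sqrt2$ is badly approximable, $|c-\nu_j|\gtrsim1/(kn)$. Therefore
\begin{equation}\label{M}
M:=n^2d(c)\gtrsim\sigma .
\end{equation}
The \emph{gap} of $(k,n)$ is the open interval with centre $c$ and radius $d(c)M^{-\tau}\ge n^{-2\tau}$. Let $K_0$ be the complement of the union of all gaps.

If $g$ vanishes outside $S_K$, the operator $\Omega_0g\cR$ corresponds to the form
\[
\mathfrak b_g(\phi,\tilde\phi)=2\pi\sum_{k,n}\int_S\frac{g\,\phi_{kn}\overline{\tilde\phi_{kn}}}{\Omega-\sigma k/n}\,da .
\]
Here the denominator is $\Omega$ when $k=0$, and the terms with $n=0\ne k$ are absent. Put $|\phi_{kn}|_*^2=\int_S(1+n^2)|\phi_{kn}|^2+|\phi_{kn}'|^2$. Then
\begin{equation}\label{trace}
\sum_{k,n}|\phi_{kn}|_*^2\lesssim\|\phi\|_\HH^2,\qquad\sup_S|\phi_{kn}|^2\lesssim(1+|n|)^{-1}|\phi_{kn}|_*^2 .
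\end{equation}

\begin{lemma}\label{cantor}
Uniformly for $\Omega\in\cC$, the function $1-\one_{K_0}(\Omega)$ has norm $O(\sigma^{-1/2})$ in $Y$ and in $H^{s-1}(S)$. If $g$ is bounded and vanishes where $\Omega\notin K_0$, then the part of $\mathfrak b_g$ with $k\ne0$ has norm $O(\|g\|_\infty\sigma^{-1/2}\log\sigma)$ on $\HH$.
\end{lemma}

\begin{proof}
To estimate the union of the gaps it suffices to consider fractions in lowest terms. Group them according to the dyadic sizes of $d=d(c)\le1$ and $M\gtrsim\sigma$. Distinct resonances with denominators at most $N$ are $\sigma N^{-2}$ apart, so each group has $O(M)$ elements. By \eqref{twist}, the preimage of each gap of the group consists of boundedly many intervals of length $O(d^{1/2}M^{-\tau})$.

The total measure of these intervals is $\lesssim\sum_{d,M}d^{1/2}M^{1-\tau}\lesssim\sigma^{-1}$. Only groups with $d\lesssim\rho^2$ meet $\{|a-a_j|<\rho\}$, and they contribute $O(\rho\sigma^{-1})$. This proves the bound in $Y$.

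The squared Gagliardo norm of an indicator function is subadditive under unions, and for an interval of length $l$ it is $O(l^{3-2s})$ in $H^{s-1}$. The squared norm is therefore
\[
\lesssim\sum_{d,M}M\,(d^{1/2}M^{-\tau})^{3-2s}\lesssim\sigma^{-1}.
\]

Let $c=\sigma k/n$ be a resonance. We use \eqref{twist} and split the integral at $|y-c|=d(c)/2$ to get
\[
\int_{\Omega\in K_0}\frac{da}{|\Omega-c|}\lesssim\int_{I\cap K_0}\frac{d(y)^{-1/2}}{|y-c|}\,dy\lesssim d(c)^{-1/2}\log M=n\,\frac{\log M}{\sqrt M}.
\]
By \eqref{M} and \eqref{trace}, the terms $\pm(k,n)$ satisfy the stated bound. If $\sigma k/n\notin I$ and $k\neq0$, then $|\Omega-\sigma k/n|\gtrsim\sigma/|n|$, and the term is $O(\|g\|_\infty\sigma^{-1})|\phi_{kn}|_*|\tilde\phi_{kn}|_*$.
\end{proof}

\subsection{The thin layer}
Let $w>0$ be small. Let $K\supset K_0$ be the complement of the union of $(\lambda-w,\lambda+w)$ and of all gaps with centre different from $\lambda$. It satisfies the condition in (P), with $\gamma$ depending on $\sigma$ and $w$. Let $a_*\in S_0$ be the point where $\Omega=\lambda$. Fix $h_0\in C_c^\infty(1,2)$ with $\int h_0(y)\,dy/y=1$, and put
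\[
h=2m\,|\Omega'(a_*)|\;h_0\Big(\frac{\Omega-\lambda}w\Big)\one_K(\Omega)\,\one_{S_0}.
\]

\begin{lemma}\label{layer}
Fix a large $\sigma$. As $w\to0$, uniformly for $\Omega\in\cC$, we have $h\to0$ in $Y$ and in $H^{s-1}$. Moreover, in the norm of forms on $\HH$,
\[
\mathfrak b_h(\phi,\tilde\phi)-4\pi m\sum_{k\ne0}\phi_{k,km}(a_*)\overline{\tilde\phi_{k,km}(a_*)}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
A resonance $c\ne\lambda$ satisfies $|c-\lambda|\ge\lambda/n$, and near $\lambda$ the gaps have radius $O(n^{-2\tau})$. So the gaps with $c\neq\lambda$ that meet $[\lambda,\lambda+2w]$ have $n\gtrsim1/w$. Those with $n\simeq N$ number $O(wN^2)$. Their total length is therefore $o(w)$, and the indicator of their preimage tends to zero in $H^{s-1}$, as in Lemma \ref{cantor}. The factor $h_0((\Omega-\lambda)/w)\one_{S_0}$ is bounded and has norm $O(w^{3/2-s})$ in $H^{s-1}$. This proves the first assertion.

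The terms with $n=km\neq0$ give the stated limit. Indeed, $h\,da/(\Omega-\lambda)$ has bounded total variation and mass $2m+o(1)$, and on its support $|\phi_{kn}(a)-\phi_{kn}(a_*)|\lesssim w^{1/2}|\phi_{kn}|_*$.

For a resonance with $|c-\lambda|\ge4w$ we have $\int|h|/|\Omega-c|\lesssim mwn$. For any other resonance $c\neq\lambda$ we have $n\gtrsim1/w$, and this integral is $O(m\log n)$. For the non-resonant terms it is $O(mw)$. By \eqref{trace}, all these terms together have norm $O(mw\log(1/w))$.
\end{proof}

\section{Main theorem}\label{s:main}

We prove Theorem \ref{main}. The parameters are chosen in the following order: $\delta$ small, $\sigma$ large, $w$ small, $\varrho$ small.

By Lemma \ref{control} there are $p_\st\in C_c^\infty(\operatorname{int}S)$, linear in $\st\in\R^{2j_0}$, with $\pi_0\Lambda p_\st'=\st$. For
\[
(\Omega,\st,\kappa)\in\mathcal P:=\cC\times\{|\st|\le\delta\}\times[3/4,5/4]
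\]
define
\[
g=(g_0+p_\st')\one_{K_0}(\Omega)-\kappa h .
\]
This function is bounded and vanishes outside $S_K$. It depends continuously on the parameters in $L^2$: by \eqref{twist}, we may approximate $\one_{K_0}$ and $\one_K$ by continuous functions, uniformly for $\Omega\in\cC$. By Lemmas \ref{cantor} and \ref{layer} we can arrange that
\begin{equation}\label{gsmall}
\|g-g_0-p_\st'\|_Y+\|g-g_0-p_\st'\|_{H^{s-1}}\le\delta^2,\qquad|\st^*|\le\delta^2,
\end{equation}
where $\st^*=(\nu_j-\Omega_0(a_j),0)_j$. Let $z_*$ be the steady solution of Lemma \ref{steady}, and put $X_*=\mathrm{id}+\xi_*$. With a standard mollifier $j_w$ at scale $w$, choose
\[
Q=\frac{\sqrt{4\pi m}}{2\pi}\int_\T e^{i(\varphi-m\theta)}\,j_w\big(x-X_*(\theta,a_*)\big)\,d\theta .
\]
By the trace inequality, $\ell_{X_*}\phi-\sqrt{4\pi m}\,\phi_{1,m}(a_*)\to0$ in $\HH^*$ as $w\to0$, uniformly on $\mathcal P$.

\subsection{Invertibility of the Rayleigh problem}
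On the streamline $a=a_*$, the Green function of $\cH$ equals $-\frac1{2\pi}\log|2\sin\frac{\theta-\theta'}2|$ plus a smooth function. Hence the functional $\phi\mapsto\phi_{k,km}(a_*)$ has squared norm $(1+O(1/m))/(4\pi m|k|)$. Let $E_k$ be its normalized Riesz vector in the complexification of $\HH$, and let $P_k$ be the orthogonal projection on $E_k$.

At $z_*$ the Rayleigh operator is diagonal in $k$. For $k=0$ it is $O(\delta)$-close to $L$. For $k\neq0$, Lemmas \ref{cantor} and \ref{layer} show that $-\Delta_{X_*}+\Omega_0g\cR$ is represented by
\[
I-\frac\kappa{|k|}P_k+O\big(\delta+\sigma^{-1/2}\log\sigma\big)+o_{w\to0}(1),
\]
uniformly in $k$. This is uniformly invertible for $|k|\ge2$. For $k=1$, problem \eqref{ray} is a small perturbation of the system
\[
(I-\kappa P_1)\phi+\dot\zeta E_1=-f,\qquad(\phi,E_1)=b .
\]
This system is uniformly invertible, and for $f=0$ it gives $\dot\zeta=(\kappa-1)b$. The mode $k=-1$ is its conjugate. Thus the Rayleigh problem of (P) is invertible at $z_*$.

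The source produced by $\dot\beta$ at $z_*$ is independent of $\varphi$. Hence $\cT(z_*)$ is the same operator in (S) and in (P), and $\dot\beta$ does not affect $\dot\zeta$.

In problem (P) we have $\cF(z_*)=(0,0,-\varrho)$. For small $\varrho$, Lemma \ref{NM} with $z_0=z_*$ and $b=\mu$ gives a solution $z=(\xi,\beta,\zeta)$. It depends continuously on $(\Omega,\st,\kappa)\in\mathcal P$ and satisfies
\begin{equation}\label{zeta}
\|z-z_*\|_\mu\le\delta^2,\qquad|\zeta/\varrho-(\kappa-1)|\le1/8 .
\end{equation}

\subsection{The fixed point argument}
Put
\[
y=\Omega-\Omega_0-\Omega_0\beta-\Lambda p_\st' .
\]
By Lemma \ref{steady}, \eqref{gsmall} and \eqref{zeta}, we have $\|y\|_{Y^2}\lesssim\delta^{4/3}$. Define
\[
\hat\st=\st^*-\pi_0 y,\qquad\hat\Omega=\Omega_0+y+\Lambda p_{\hat\st}',
\]
and let $\hat\kappa$ be the point of $[3/4,5/4]$ nearest to $\kappa-\operatorname{Re}\zeta/\varrho$. Then $\pi_0(\hat\Omega-\Omega_0)=\st^*$ and $|\hat\st|+\|\hat\Omega-\Omega_0\|_{Y^2}\lesssim\delta^{4/3}$.

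For small $\delta$, the map $(\Omega,\st,\kappa)\mapsto(\hat\Omega,\hat\st,\hat\kappa)$ is therefore a continuous map of the compact convex set $\mathcal P$ into itself. By Schauder's theorem it has a fixed point. There $\beta=0$, by the definition of $y$. By \eqref{zeta}, $\kappa$ is not an endpoint of its interval, so $\operatorname{Re}\zeta=0$. Lemma \ref{recover} now gives a Lipschitz solution of \eqref{euler} with minimal period $2\pi/\sigma$.

\subsection{Distance to the steady state}
By \eqref{gsmall}, $\|\varpi_g-\omega_0\|_{H^s}\lesssim\delta$. Since $H^2\subset C^{1,1/2}$ in one dimension, $X(\varphi,\cdot)$ is $O(\delta)$-close to the identity in $C^{1,1/2}$, uniformly in $\varphi$. Functions of class $C^{1/2}$ are multipliers on $H^{s-1}$, so composition with $X^{-1}$ is bounded on $H^s$. Therefore
\[
\|\omega-\omega_0\|_{H^s}\le\|(\varpi_g-\omega_0)\circ X^{-1}\|_{H^s}+C\|\omega_0\circ X^{-1}-\omega_0\|_{C^{1,1/2}}\lesssim\delta .
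\]
The constant is independent of $\sigma$, $w$ and $\varrho$. This proves the first assertion of Theorem \ref{main}.

Suppose finally that $\omega_0$ is constant and some streamline is twisted. Then $\psi_0$ is already prepared, with $\cA$ a thin annulus of twisted streamlines. In this case $j_0=0$ and $g=-\kappa h$, so \eqref{gsmall} is achieved by the choice of $w$ alone. The lower bound on $\sigma$ is then independent of $\delta$, and hence of $\epsilon$.\qed

\section{Circular flows}\label{s:circ}

In this section $(r,\theta)$ are polar coordinates, with $r_1=0$ for the disc. For a radial flow, $\Omega=\psi'/r$ is the signed angular velocity, and $\omega'=r^{-2}(r^3\Omega')'$.

\subsection{Proof of Theorem \ref{circular}}
After a small smooth radial perturbation supported in $r_1<r<r_2$, we may assume that $\Omega$ is not constant. Let $\lambda\ne0$ be a regular value that $\Omega$ attains, but not at $r_1$ or $r_2$.

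We use the following modification at a radius $R$ with $\Omega(R)=\lambda$. Given a smooth $f$ supported very near $R$, solve $(r^3v')'=r^2f$ with $v(R)=v'(R)=0$. Multiply $v$ by a fixed cutoff equal to $1$ near $R$, and add the result to $\Omega$. This multiplies $\Omega-\lambda$ by $1+O(\|f\|_{L^1})$. It changes $\omega'$ by $f$ plus a smooth term of size $O(\|f\|_{L^1})$ that vanishes near $\{\Omega=\lambda\}$. The change of $\omega$ in $H^{3/2}$ is $O(\|f\|_{H^{1/2}})$.

For $\chi\in C_c^\infty(\R)$ put
\[
\chi_N(r)=\frac1N\sum_{j=N+1}^{2N}\chi\big(2^j(r-R)\big).
\]
The summands are almost orthogonal in $\dot H^{1/2}$, so $\|\chi_N\|_{H^{1/2}}\lesssim N^{-1/2}$.

First take $f=-\omega'\chi_N$, with $\chi=1$ near $0$, at each radius where $\Omega=\lambda$. At an arbitrarily small cost in $H^{3/2}$, this makes $\omega'$ vanish near $\{\Omega=\lambda\}$. The same then holds for all $\lambda$ in a small interval, and there $V=\omega'/(r(\Omega-\lambda))$ is uniformly bounded. For every large $\sigma$ we can choose $\lambda$ in this interval and $m\in\mathbb N$ with $m|\lambda|=\sigma$ and $m^2/r^2+V>0$. For the Taylor--Couette flow this first step is unnecessary, since $V=0$, and every $m\ge1$ is allowed.

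Next, at one radius $R$ with $\Omega(R)=\lambda$, take $f=-\kappa R\,\Omega'(R)\chi_N$. Here $0\le\chi\in C_c^\infty(1,2)$ and $\int\chi(y)\,dy/y=1$. Denote the new flow by $\psi_\kappa$. As $N\to\infty$, its potential $V_\kappa$ converges to $V-\kappa\delta_R$ as a form on $H^1$, uniformly for bounded $\kappa$.

The function $\Psi_\kappa=\psi_\kappa-\lambda r^2/2$ is strictly monotone between the radii where $\Omega=\lambda$, and $\omega_\kappa$ is constant near those radii. Hence $\omega_\kappa=F_\kappa(x,\Psi_\kappa)$, where $F_\kappa$ is smooth, is locally independent of $x$ for values near $\Psi_\kappa(x)$, and has $V_\kappa$ as its derivative in the second variable. We solve
\begin{equation}\label{semi}
\phi=\mathcal G\big[F_\kappa(x,\Psi_\kappa+\phi)-\omega_\kappa\big]
\end{equation}
among $C^{2,1/2}$ functions that are even and $2\pi/m$-periodic in $\theta$. The operator $\mathcal G$ inverts $\Delta$ with Dirichlet conditions on the nonzero modes, and with zero Cauchy data at $r_1$ on the mode zero. A small solution of \eqref{semi} is smooth by elliptic regularity. It gives a solution of \eqref{euler} that rotates with angular velocity $\lambda$.

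On the mode zero, $\mathcal GV_\kappa$ is a Volterra operator and has no nonzero eigenvalue. On a mode $n\in m\mathbb N$, the operator $-\Delta_n+V$ is positive and strictly increasing in $n$. Hence $-\Delta_n+V-\kappa\delta_R$ is positive for $\kappa<\kappa_n$, and it is nondegenerate with exactly one negative direction for $\kappa>\kappa_n$, where $0<\kappa_m<\kappa_{2m}<\cdots$.

Fix $\kappa_-<\kappa_m<\kappa_+<\kappa_{2m}$ and take $N$ large. The Leray--Schauder index of $\phi=0$ in \eqref{semi} is $1$ at $\kappa_-$ and $-1$ at $\kappa_+$. By Krasnosel'skii's theorem \cite[Section II.3]{Ki}, nonzero solutions bifurcate at some $\kappa$ in between. After normalization they accumulate at a kernel element, which lies in the mode $m$. So their minimal angular period is $2\pi/m$. Their vorticities converge in $C^2$ to $\omega_\kappa$, which is as close as we wish to $\omega_0$ in $H^{3/2}$.\qed

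\subsection{Proof of Theorem \ref{rigid}}
As in \cite{LZ}, the key is Hardy's inequality at the critical layer. We may assume $s=1+\varsigma$ with $1/2<\varsigma<1$. Let $\tilde\omega$, $\tilde u$ be the deviations of $\omega$ and of the polar components of the velocity from their averages in $(t,\theta)$. The angular velocity $\Omega(r)$ of the averaged flow is $C^1$-close to $A+B/r^2$, and
\[
(\p_t+\Omega\p_\theta)\tilde\omega=f:=-\tilde u\cdot\nabla\omega .
\]
Use the variable $y=\pi\log(r/r_1)/\log(r_2/r_1)\in(0,\pi)$ and the weight $d=\sin y$. Expand in Fourier series in $(t,\theta)$, with $\sigma=2\pi/T$, and put
\[
\mathcal N^2=\sum_{k,n}(1+n^2)\|d\,\tilde u_{kn}\|^2_{H^\varsigma(0,\pi)}<\infty .
\]
Since $H^\varsigma$ is an algebra and $H^1_\theta\subset L^\infty_\theta$, we have $\sum\|d\,f_{kn}\|_{H^\varsigma}^2\lesssim\epsilon^2\mathcal N^2$.

For $n=0\ne k$ we have $\|d\,\tilde\omega_{k0}\|_{H^\varsigma}\lesssim T_0\|d\,f_{k0}\|_{H^\varsigma}$. This norm controls $\|\tilde\omega_{k0}\|_{L^1}$, because $d\,\tilde\omega_{k0}$ is H\"older continuous and vanishes at the endpoints. Since $r\tilde u^\theta_{k0}=\int_{r_1}^r\tilde\omega_{k0}\,r\,dr$, we get $\|d\,\tilde u_{k0}\|_{H^\varsigma}\lesssim T_0\|d\,f_{k0}\|_{H^\varsigma}$.

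For $n\ne0$, extend $\Omega$ to a bi-Lipschitz function of $y\in\R$, and extend $d\,f_{kn}$ by zero. The latter belongs to $H^\varsigma(\R)$ and vanishes at the point $y_c$ where $n\Omega=\sigma k$. Hardy's inequalities give
\[
\big\||y-y_c|^{-\varsigma}d\,f_{kn}\big\|_{L^2}\lesssim\|d\,f_{kn}\|_{H^\varsigma},\qquad\big\||y-y_c|^{\varsigma-1}G\big\|_{L^2}\lesssim\|G\|_{H^{1-\varsigma}} .
\]
By duality, $W=r^2\tilde\omega_{kn}$ satisfies $\|d\,W\|_{H^{\varsigma-1}}\lesssim|n|^{-1}\|d\,f_{kn}\|_{H^\varsigma}$.

Extend $W$ as an odd $2\pi$-periodic function, with Fourier coefficients $W_j$. The coefficients of $d\,W$ are proportional to $W_{j+1}-W_{j-1}$. Since $W_0=0$ and $W_{-1}=-W_1$, the discrete Hardy inequality gives
\[
\sum_{j\neq0}|j|^{2\varsigma-4}|W_j|^2\lesssim\|d\,W\|_{H^{\varsigma-1}}^2 .
\]
The components of $r\tilde u_{kn}$ have coefficients $m_jW_j$. Here $m_j$ is a constant multiple of $j/(j^2+c_0n^2)$ or of $n/(j^2+c_0n^2)$, with $c_0>0$ fixed. Uniformly in $n$, we have $|m_j|\lesssim(1+|j|)^{-1}$ and $|m_{j+1}-m_{j-1}|\lesssim(1+|j|)^{-2}$. Hence $\|d\,\tilde u_{kn}\|_{H^\varsigma}\lesssim\|d\,W\|_{H^{\varsigma-1}}$.

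Summing over all modes, we find $\mathcal N\lesssim(1+T_0)\epsilon\,\mathcal N$. For small $\epsilon$ this forces $\tilde u=0$.\qed

\section{Appendix}

\subsection{Flattening near the critical values}

\begin{lemma}\label{flatten}
Every nondegenerate steady state is a limit, in the $H^s$ norm of the vorticity, of flat steady states with the same circulations.
\end{lemma}

\begin{proof}
We use three facts.

(i) If $\psi\in C^2(\overline D)$ and $h\ge0$, then $\int_Dh(\psi)|\nabla\psi|^2\le C\|h\|_{L^1}$, with $C$ depending on $\|\psi\|_{C^2}$. To see this, write the integrand as $\nabla P(\psi)\cdot\nabla\psi$ with $P'=h$, and integrate by parts. It follows that $G\mapsto G(\psi)$ is bounded from $H^i(\R)$ to $H^i(D)$ for $i=1,2$. By interpolation it is bounded for $i=s$.

(ii) There is $c>0$ with $|\psi_0^{-1}(E)|\lesssim|E|^c$ for all $E\subset\R$. Indeed, $\nabla\psi_0$ vanishes to finite order at every point of $\overline D$. In the interior this is Carleman's unique continuation theorem for $\Delta v=F'(\psi_0)v$. At a boundary point $x_0$ of infinite order we would have $F(\psi_0(x_0))=0$, and the same theorem would apply to $\psi_0-\psi_0(x_0)$ after a conformal map and an odd reflection. The one-dimensional sublevel set estimate now gives $|\{|\nabla\psi_0|<y\}|\lesssim y^{c'}$ for some $c'>0$. By (i), $|\psi_0^{-1}(E)|\lesssim y^{c'}+y^{-2}|E|$, and we optimize in $y$.

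(iii) Yomdin's quantitative Sard theorem \cite{Yo} states that, for a $C^k$ function $f$ on a planar disc, the set $\{f(x):|\nabla f(x)|\le w\}$ can be covered by $O(w^{-2/k})$ intervals of length $w$.

Let $E_w$ be such a union of $N$ intervals for a smooth extension of $\psi_0$, chosen to contain also the boundary values of $\psi_0$. Then $N=O(w^{-\vartheta})$ for every $\vartheta>0$. Let $\mathcal I$ range over the components of the $3w$-neighbourhood of $E_w$. Choose $c_{\mathcal I}\in\mathcal I$, and a cutoff $\chi_{\mathcal I}\in C_c^\infty(\mathcal I)$ at scale $w$ that equals $1$ at the points within $2w$ of $E_w$. Put
\[
G=\sum_{\mathcal I}\chi_{\mathcal I}\,\big(F(c_{\mathcal I})-F\big).
\]
Then $|G^{(i)}|\lesssim Nw^{1-i}$ for $i\le2$, and the support of $G$ has measure $O(Nw)$. Hence $\|G\|_{H^s}\lesssim N^{3/2}w^{3/2-s}\to0$.

By (ii), uniformly for $\|\phi\|_{C^1}\le w$,
\[
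\|G(\psi_0+\phi)\|_{L^4}=o(w),\qquad\|G'(\psi_0+\phi)\|_{L^4}=o(1).
\]
The inverse of $\Delta-F'(\psi_0)$ maps $L^4$ to $W^{2,4}\subset C^1$. The contraction principle therefore gives $\psi_1=\psi_0+\phi$, with $\phi\in\cH$ and $\|\phi\|_{C^1}\le w$, that has the circulations of $\psi_0$ and solves $\Delta\psi_1=(F+G)(\psi_1)$.

This solution is smooth, and it is nondegenerate for small $w$. Its vorticity converges to $\omega_0$ in $W^{1,4}$, so $\psi_1\to\psi_0$ in $C^2$. By (i) the vorticity also converges in $H^s$. All critical and boundary values of $\psi_1$ lie within $w$ of $E_w$, where $F+G$ is locally constant. Hence $\psi_1$ is flat.
\end{proof}

\subsection{Proof of Lemma \ref{control}}
For a test function $P$ on a family of streamlines, $\int P(\psi)\,dx=2\pi\int P\,\Omega^{-1}da$. Differentiating this identity along $\psi^\st$ gives
\[
\dot\Omega=\Omega^2\,\p_a\big(\av{\dot\psi}/\Omega\big).
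\]
Take $p=R''$, where $R(a)=\rho^iR_0((a-a_j)/\rho)$, $R_0\in C_c^\infty(\R)$ and $i\in\{1,2\}$. Then
\[
L\big(R\,|\nabla\psi|^{-2}\big)=R''+c_1R'+c_2R
\]
with smooth $c_1,c_2$. The last two terms are $O(\rho^{1/4})$ in $L^4$ if $i=1$, and $O(\rho^{1/2})$ in $C^{1/2}$ if $i=2$. Thus $\dot\psi=R|\nabla\psi|^{-2}+o(1)$ in $C^i$ as $\rho\to0$. Uniformly in $a$, we obtain
\begin{equation}\label{local}
\p_a^{i-1}\dot\Omega=\Omega\,\av{|\nabla\psi|^{-2}}\,R_0^{(i)}\Big(\frac{a-a_j}\rho\Big)+o(1),
\end{equation}
and $\dot\Omega=o(1)$ if $i=2$.

Suppose that a linear combination of the $\dot\Omega(a_j)$ and $\dot\Omega'(a_j)$ vanishes for all $p$. The choice $i=2$ shows that the coefficients of the $\dot\Omega'(a_j)$ are zero. The choice $i=1$ then shows that the others are zero.\qed

\subsection{Isochronous centres}

\begin{lemma}\label{centre}
Let $\psi$ be flat, with a nondegenerate extremum at an interior point near which no streamline is twisted. Then at least one of the following holds.
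\begin{enumerate}
\item $D$ is a disc and $\psi$ is radial.
\item There are arbitrarily small smooth perturbations of $\psi$, obtained by changing the vorticity law near the extremum, that are flat and have a twisted streamline surrounding the extremum and enclosing a region of constant vorticity.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the extremum is at $0$ and that $\psi=\psi(0)+\mathsf q+O(|x|^3)$, with $\mathsf q$ a positive quadratic form. We measure levels from $\psi(0)$. Let $b_0,b_1,b_2\in C_c^\infty(0,\infty)$ have supports in three disjoint intervals, in increasing order. Put $p_i=b_i''(\cdot/\rho^2)$ near $0$, with $\rho$ small. Perturb the vorticity law by $\st_1p_1+\st_2p_2$, and let $\dot\psi_i=L^{-1}p_i$.

Suppose that (2) fails. Then for small $\st$ the period is constant on an interval of levels containing the support of $p_0$. Hence $\int P_0(\psi^\st)\,dx=0$ for $P_0=\rho^2b_0'(\cdot/\rho^2)$. Apply $\p_{\st_1}\p_{\st_2}$ at $\st=0$ and use the symmetry of $L$ to get
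\[
\int p_0'\dot\psi_1\dot\psi_2+p_1'\dot\psi_0\dot\psi_2+p_2'\dot\psi_0\dot\psi_1+(\p_a^2\omega)\,\dot\psi_0\dot\psi_1\dot\psi_2=0 .
\]
The source $p_i(\psi)$ has integral zero, because the period is constant. Its Newtonian potential is therefore $O(\rho^3)$ away from $0$, with all derivatives. Since $L=\Delta$ near $0$, this potential differs from $\dot\psi_i$ by $O(\rho^3)$ uniformly. Thus $\rho^{-2}\dot\psi_i(\rho\,\cdot)$ converges locally uniformly to the Newtonian potential $V_i$ of $b_i''(\mathsf q)$. Dividing by $\rho^4$ and letting $\rho\to0$, we find
\[
\int_{\R^2}b_0'''(\mathsf q)V_1V_2+b_1'''(\mathsf q)V_0V_2+b_2'''(\mathsf q)V_0V_1=0 .
\]

By Newton's theorem, the potential of a density that depends only on $\mathsf q$ is constant in the cavity of its support. So the first term vanishes. The second term equals $V_2(0)\int b_1'''(\mathsf q)V_0$, which vanishes by the same theorem and the symmetry of the Newtonian kernel.

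Since $b_2$ is arbitrary, the mean of $V_0V_1$ over $\{\mathsf q=b\}$ is a quadratic polynomial in $b$ beyond the support of $b_1$. It tends to zero at infinity, so it vanishes. Now let $b_0$ and $b_1$ both tend to the Dirac mass at $1$. Outside $\{\mathsf q\le1\}$, both $V_0$ and $V_1$ converge to the same nonzero multiple of
\[
\p_b^2\big|_{b=1}\log\Big|z+\sqrt{z^2-b\,\mathsf f^2}\Big|,\qquad z=x_1+ix_2,
\]
where $\pm\mathsf f$ are the foci of $\{\mathsf q=1\}$. The square of this function has mean zero on each outer ellipse, so the function vanishes. Its leading term at infinity is a nonzero multiple of $\operatorname{Re}(\mathsf f^4z^{-4})$. Hence $\mathsf f=0$, that is, $\mathsf q=c|x|^2$.

Near $0$ the vorticity is now $4c$ and the period is $\pi/c$. A small streamline of length $l$ that encloses area $\mathsf S$ satisfies
\[
l^2\le\oint|\nabla\psi|\,\oint|\nabla\psi|^{-1}=4c\,\mathsf S\cdot\frac\pi c=4\pi\mathsf S .
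\]
By the isoperimetric inequality it is a circle, and so $\psi$ is radial near $0$. The function $x\wedge\nabla\psi$ solves $\Delta v=(\p_a\omega)v$, so it vanishes throughout $D$ by unique continuation. If a component of $\p D$ were not a circle centred at $0$, then $\psi$ would be constant on an open set, and hence everywhere. This gives (1).
\end{proof}

\subsection{Proof of Proposition \ref{prep}}
By Lemma \ref{flatten} we may start from a flat state. We first make the boundary curves of $\cA$ twisted, one at a time. Being twisted is stable under later small smooth perturbations.

Starting from a boundary curve of $\cA$, follow its family of streamlines away from $\cA$. If we meet a twisted streamline before meeting another component of $\cA$, we enlarge $\cA$ up to it. If we meet another component first, we merge the two components.

Otherwise the period is constant along the rest of the family. By continuous dependence on initial data, the streamlines then converge either to a component of $\p D$ without stagnation points, or to a stagnation point.

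\emph{A boundary component.} Use \eqref{local} with $i=2$, with $a_j$ replaced by the boundary value, and with $R_0(y)=y^2$ near $0$. The proof of \eqref{local} still applies, since $R|\nabla\psi|^{-2}$ vanishes to second order on the boundary. The function $p$ is constant near the boundary, and $\dot\Omega'\ne0$ there. So a small perturbation creates a twisted streamline beyond which the vorticity is constant.

\emph{A stagnation point.} The nested streamlines enclose this point, so it is an interior strict extremum. The constant vorticity near it is nonzero by the maximum principle. The linearized flow is thus nontrivial and periodic, so the Hessian is definite, and Lemma \ref{centre} applies. Either we have reached a circular flow in a disc and we stop, or we obtain a twisted streamline beyond which the vorticity is constant.

In both cases we enlarge $\cA$ up to the new twisted streamline. After finitely many steps $\Omega'\ne0$ on $\p S$, so the zeros of $\Omega'$ form a compact subset of $\operatorname{int}S$. By Lemma \ref{control}, there are finitely many $p_i\in C_c^\infty(\operatorname{int}S)$ such that at each of these zeros some $\dot\Omega[p_i]'$ is nonzero. Perturb the vorticity law by $\sum\st_ip_i$. For small $\st$, zero is a regular value of $(a,\st)\mapsto\p_a\Omega^\st(a)$. By Sard's theorem, for almost every small $\st$ all the zeros of $\p_a\Omega^\st$ are simple. The corresponding steady states are prepared.\qed

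\end{document}
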